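\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{a4,times,amsmath,amssymb,amsthm,enumerate}
\usepackage[round]{natbib}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{propos}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{Remark}[theorem]{Remark}
\newtheorem{Example}[theorem]{Example}
\newcommand{\real}{\mathbb R}
\newcommand{\integer}{\mathbb Z}
\newcommand{\torus}{\mathbb T}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\newcommand{\HS}{\mathrm{HS}}

\title{On the isomorphism problem for stationary log-concave processes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

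\begin{abstract}
The ergodic properties of a stationary Gaussian process can be read off from its spectral measure. We show that the same is true of every stationary process with log-concave finite dimensional distributions. The discrete, singular continuous and absolutely continuous spectral components of such a process are independent. The singular continuous component is always Gaussian, and the absolutely continuous one is Bernoulli. Hence every ergodic log-concave process is isomorphic to the Gaussian process with the same covariance. For log-concave processes this determines which spectral measures force Gaussianity, a problem going back to Foia\c{s} and Str\u{a}til\u{a}, and it proves Pinsker's product conjecture. We also treat random fields on $\integer^d$, where Gaussianity requires a geometric condition on the spectral measure.
\end{abstract}

\section{Introduction}\label{sec:1}

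Let $X=(X_n)_{n\in\integer}$ be a centered, square integrable stationary process with values in $\real^m$. Its (trace) spectral measure $\sigma$ on $\torus=\real/2\pi\integer$ is given by
\begin{equation}\label{eq:1.1}
 E\langle X_0,X_n\rangle=\int e^{in\theta}\,d\sigma(\theta).
\end{equation}
Splitting $\sigma$ into its pure point, singular continuous and absolutely continuous parts splits the process into three uncorrelated stationary processes,
\begin{equation}\label{eq:1.2}
 X=X^{\rm pp}+X^{\rm sc}+X^{\rm ac}.
\end{equation}
For Gaussian $X$ the three summands are independent, and $\sigma$ governs the dynamics. By the theorem of Maruyama, Fomin and Grenander, $X$ is ergodic if and only if $\sigma$ has no atoms (see \citealp{CFS}). Moreover $X^{\rm sc}$ has entropy zero and $X^{\rm ac}$ is Bernoulli, so $X$ is then the product of a system of entropy zero and a Bernoulli shift.

Beyond the Gaussian case the covariance usually says very little. Two classical problems ask what survives. The first starts from the theorem of \citet{FS}: an ergodic process whose spectral measure is continuous and carried by a symmetrized Kronecker set must be Gaussian. Which spectral measures have this property? See \citet{LPT} for further examples and for their role in the theory of joinings. Continuity and singularity of $\sigma$ are not enough, as the $\pm1$ valued Thue--Morse process shows. The second problem is Pinsker's conjecture that every ergodic system is the product of a zero entropy system and a $K$-system. It was disproved by \citet{Or73}, and \citet{Austin} proved a weak form of it. So one asks for natural classes of processes in which it holds.

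We call $X$ \emph{log-concave} if all its finite dimensional distributions are log-concave in the sense of \citet{Borell}; degenerate laws are allowed. This class contains the Gaussian processes, the moving averages of i.i.d.\ log-concave variables, and all stationary weak limits of finite volume Gibbs measures with convex interactions, including those with hard convex constraints. \citet{BM} proved a Shannon--McMillan--Breiman theorem for log-concave processes with densities. We know of no earlier description of the dynamical systems that arise from this class.

In this paper we solve both problems for log-concave processes, by means of the following structure theorem (Theorems \ref{theo:3.5} and \ref{theo:4.3}). No regularity, uniform convexity or mixing is assumed.

\medskip\noindent
\emph{If $X$ is log-concave, then the three processes in \eqref{eq:1.2} are independent, $X^{\rm sc}$ is Gaussian, and $X^{\rm ac}$ is either zero or a Bernoulli process of infinite entropy. If $X$ is also ergodic, then it is isomorphic to the Gaussian process with the same covariance.}

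\medskip
In particular a spectral measure forces a real log-concave process to be Gaussian exactly when it is continuous and singular. The Foia\c{s}--Str\u{a}til\u{a} problem for arbitrary ergodic processes is not settled here, and we have not seen the log-concave case stated as a conjecture.

The main point is the Gaussianity of $X^{\rm sc}$. It does not follow from the central limit theorem for convex sets of \citet{Kl07}, which is an approximate statement about most linear functionals. We need an exact statement about all of them. We consider a functional whose cumulant of a given order is almost maximal. Its times of almost return form an approximate subgroup of $\integer$, which must be finite when the spectrum is continuous. So the functional is almost mixing. A weighted estimate for Stein kernels then shows that an almost mixing functional with singular spectrum is almost Gaussian.

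Section \ref{sec:2} collects the facts on cumulants that we need. In Section \ref{sec:3} we prove independence and Gaussianity. Section \ref{sec:4} treats the absolutely continuous component by a stationary coupling argument and gives the isomorphism theorem. In Section \ref{sec:5} we extend the results to random fields. Two auxiliary results are proved in the appendix.

\section{Cumulants of log-concave families}\label{sec:2}

With a view to Section \ref{sec:5} we allow the index set $\integer^d$, $d\ge1$, in all auxiliary results. So let $X=(X_n)_{n\in\integer^d}$ be a centered stationary log-concave field with values in $\real^m$, realized on its path space. Let $U^n$ be the shift operators, $U^nX_0=X_n$. Let $\cH$ be the closed real linear span in $L^2$ of the components of all $X_n$. We write $\|\cdot\|$ for the $L^2$-norm and $\rightharpoonup$ for weak convergence.

Each $h\in\cH$ has a symmetric spectral measure $\sigma_h$ on $\torus^d$, defined by $E[h\,U^nh]=\int e^{in\cdot\theta}d\sigma_h(\theta)$, and $\sigma_h\ll\sigma$. For a symmetric Borel set $A$, the space $\cH(A)=\{h:\sigma_h(A^c)=0\}$ is closed and invariant, with orthogonal complement $\cH(A^c)$. The Lebesgue decomposition of $\sigma$ with respect to the Haar probability measure $\lambda$ gives
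\[
 \cH=\cH^{\rm ac}\oplus\cH^{\rm s},\qquad\text{and for }d=1\quad \cH^{\rm s}=\cH^{\rm pp}\oplus\cH^{\rm sc}.
\]
The summands in \eqref{eq:1.2} are the orthogonal projections of $X$ onto these spaces. Subspaces of $\cH$ are called independent if the $\sigma$-fields they generate are independent.

Log-concavity is preserved by linear maps and by weak limits. So every finite family in $\cH$ is log-concave, and $\|h\|_{L^q}\le Cq\|h\|$ for $h\in\cH$ and $q\ge2$ (\citealp{Borell}). Hence $K(h)=\log Ee^h$ is finite and analytic near $0$. The joint cumulants $\kappa(h_1,\dots,h_p)$ are symmetric $p$-linear forms on $\cH$ with
\begin{equation}\label{eq:2.1}
 |\kappa(h_1,\dots,h_p)|\le C_p\|h_1\|\cdots\|h_p\|.
\end{equation}
We write $\kappa_p(h)$ if all $p$ arguments equal $h$, and $\kappa_{a,b}(h,h')$ if $a$ arguments equal $h$ and $b$ equal $h'$. Then $h$ is Gaussian if and only if $\kappa_p(h)=0$ for all $p\ge3$. Likewise $h$ and $h'$ are independent if and only if $\kappa_{a,b}(h,h')=0$ for all $a,b\ge1$. By characteristic functions, two subspaces are independent as soon as each element of the first is independent of each element of the second.

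Our analytic tool is the Stein kernel of \citet{Fathi}, which satisfies \eqref{eq:2.2} and \eqref{eq:2.3} below. To the best of our knowledge, the bound \eqref{eq:2.4} is due to \citet{CK} for $B=I$ in the isotropic case, and to \citet{Letwin} in general. We give a proof in Appendix \ref{sec:A}, so that nothing depends on these preprints.

\begin{propos}\label{prop:2.1}
Let $Z$ be a centered log-concave vector in $\real^k$ with covariance matrix $\Sigma$. There is a positive semidefinite symmetric random matrix $\tau$, a function of $Z$, with $E\tau=\Sigma$ and the following properties. For every $C^1$ function $f$ whose gradient has polynomial growth,
\begin{align}
 E[Zf(Z)]&=E[\tau\nabla f(Z)],\label{eq:2.2}\\
 \Var f(Z)&\le E\langle\tau\nabla f(Z),\nabla f(Z)\rangle.\label{eq:2.3}
\end{align}
For every positive semidefinite matrix $B$,
\begin{equation}\label{eq:2.4}
 E\|B^{1/2}(\tau-\Sigma)B^{1/2}\|_{\HS}^2\le\tr(B\Sigma B\Sigma).
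\end{equation}
In particular $E\|\tau\|_{\HS}^2\le2\tr\Sigma^2$.
\end{propos}

The first consequence is that a cumulant with one fixed argument is weakly continuous in the others.

\begin{lemma}\label{lem:2.2}
\begin{enumerate}[a)]
\item If $h\in\cH$ and $w_k^j\rightharpoonup w^j$ in $\cH$ for $1\le j\le b$, then
\[
 \kappa(h,w_k^1,\dots,w_k^b)\to\kappa(h,w^1,\dots,w^b).
\]
\item If $w_k\rightharpoonup w$, then $\kappa_p(w_k)-\kappa_p(w)-\kappa_p(w_k-w)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $v_k\rightharpoonup0$. We first show that $\Cov(h^a,v_k^b)\to0$ for all $a,b\ge1$. Otherwise, along a subsequence, these covariances have a fixed sign and modulus at least $\varepsilon>0$. Along a further subsequence, $|E[v_kv_l]|\le2^{-k-l}$ for $k\ne l$. Then $Z=(v_1,\dots,v_N)$ has $\tr\Sigma^2\le CN$. The function $f(z)=N^{-1}\sum_k z_k^b$ satisfies $E|\nabla f(Z)|^4\le CN^{-2}$. By Proposition \ref{prop:2.1},
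\[
 \Var f(Z)\le\big(E\|\tau\|_{\HS}^2\big)^{1/2}\big(E|\nabla f(Z)|^4\big)^{1/2}\le CN^{-1/2}.
\]
For large $N$ this contradicts $|\Cov(h^a,f(Z))|\ge\varepsilon$.

So the mixed moments of $h$ and $v_k$, which are bounded, factorize asymptotically. Therefore $\kappa_{a,b}(h,v_k)\to0$ for all $a,b\ge1$. This gives b) on expanding $\kappa_p(w+(w_k-w))$. By polarization, every cumulant tends to $0$ whose arguments are either fixed or weakly null, with at least one of each kind. Now a) follows on writing $w_k^j=w^j+(w_k^j-w^j)$.
\end{proof}

The Appell polynomials $A_{a,b}$ of a pair $s,r\in\cH$ are defined by
\[
 \exp\{\alpha x+\beta y-K(\alpha s+\beta r)\}=\sum_{a,b\ge0}\frac{\alpha^a\beta^b}{a!\,b!}A_{a,b}(x,y).
\]
Comparing coefficients gives, for $(a,b)\ne(0,0)$,
\begin{equation}\label{eq:2.5}
 \partial_xA_{a,b}=aA_{a-1,b},\qquad EA_{a,b}(s,r)=0,\qquad E[sA_{a,b}(s,r)]=\kappa_{a+1,b}(s,r).
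\end{equation}
We also compare coefficients in
\[
 E\big[e^{h-K(h)}e^{h'-K(h')}\big]=\exp\{K(h+h')-K(h)-K(h')\},
\]
with $h=\alpha s+\beta r$ and $h'=U^n(\alpha's+\beta'r)$. This shows that for $(a,b)\ne(0,0)$ the correlation
\begin{equation}\label{eq:2.6}
 E\big[A_{a,b}(s,r)\,A_{a,b}(U^ns,U^nr)\big]
\end{equation}
is a universal linear combination of nonempty products of \emph{linking} cumulants. These are cumulants with at least one argument from $\{s,r\}$ and at least one from $\{U^ns,U^nr\}$. Each product contains the argument $U^nr$ exactly $b$ times.

\section{Stationary processes with singular spectrum}\label{sec:3}

Throughout, $\Lambda$ is a cube in $\integer^d$ with $N$ sites, and $N\to\infty$. Singularity of the spectrum enters only through the following lemma.

\begin{lemma}\label{lem:3.1}
Let $s\in\cH^{\rm s}$, and let $\Sigma$ be the covariance matrix of $(U^ns)_{n\in\Lambda}$. Then $N^{-1}\tr\Sigma^{1/2}\to0$.
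\end{lemma}

\begin{proof}
Let $e_\theta=N^{-1/2}(e^{in\cdot\theta})_{n\in\Lambda}$. Then $f_\Lambda(\theta)=\langle\Sigma e_\theta,e_\theta\rangle$ is the Fej\'er mean of $\sigma_s$. For every continuous $g>0$,
\[
 \frac1N\tr\Sigma^{1/2}=\int\langle\Sigma^{1/2}e_\theta,e_\theta\rangle\,d\lambda\le\int\sqrt{f_\Lambda}\,d\lambda
 \le\frac12\int\Big(gf_\Lambda+\frac1g\Big)d\lambda.
\]
The right side tends to $\frac12\int g\,d\sigma_s+\frac12\int g^{-1}d\lambda$. Choose a compact set $F$ and an open set $O\supset F$ with $\sigma_s(F^c)\le\varepsilon^2$ and $\lambda(O)\le\varepsilon^2$. Take $\varepsilon\le g\le1/\varepsilon$ with $g=\varepsilon$ on $F$ and $g=1/\varepsilon$ off $O$. Then the limit is $O(\varepsilon)$.
\end{proof}

A Gaussian variable satisfies the integration by parts formula of Stein's method. The next lemma bounds the defect in this formula by correlations at infinity.

\begin{lemma}\label{lem:3.2}
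Let $s\in\cH^{\rm s}$ with $\|s\|=1$, and let $r\in\cH^{\rm ac}$ with $\sigma_r\le\lambda$. For a polynomial $P(x,y)$ put $\xi=\partial_xP(s,r)-E\,\partial_xP(s,r)$. Then
\begin{equation}\label{eq:3.1}
 \big|E[sP(s,r)]-E\,\partial_xP(s,r)\big|^2\le\limsup_{|n|\to\infty}\big|E[\xi\,U^n\xi]\big|.
\end{equation}
\end{lemma}

\begin{proof}
Apply Proposition \ref{prop:2.1} to $Z=\big((U^ns)_{n\in\Lambda},(U^nr)_{n\in\Lambda}\big)$. Its covariance matrix is block diagonal, with blocks $\Sigma$ and $\Sigma'\le I$. Let $\tau^{11}$ and $\tau^{12}$ be the upper blocks of $\tau$. Put $\zeta=\partial_yP(s,r)$, and let $D$ and $D'$ be the diagonal matrices with entries $U^n\xi$ and $U^n\zeta$.

Let $\Delta$ be the difference on the left of \eqref{eq:3.1}. We apply \eqref{eq:2.2} to $P(U^ns,U^nr)$ and average over $n\in\Lambda$. Since $E\tau^{11}=\Sigma$ has diagonal entries $1$, we get
\[
 \Delta=T_1+T_2,\qquad T_1=\frac1NE\tr\big((\tau^{11}-\Sigma)D\big),\qquad T_2=\frac1NE\tr(\tau^{12}D').
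\]
Let $C=(\Sigma+\varepsilon I)^{1/2}$. Then $\tr(C^{-1}\Sigma C^{-1}\Sigma)\le\tr\Sigma=N$ and $\tr(\Sigma'^2)\le N$. Inequality \eqref{eq:2.4}, with $B=\operatorname{diag}(C^{-1},0)$ and with $B=\operatorname{diag}(C^{-1},I)$, gives
\[
 E\|C^{-1/2}(\tau^{11}-\Sigma)C^{-1/2}\|_{\HS}^2\le N,\qquad 2E\|C^{-1/2}\tau^{12}\|_{\HS}^2\le2N.
\]
We pair these two matrices with $C^{1/2}DC^{1/2}$ and $C^{1/2}D'$, use the Cauchy--Schwarz inequality, and let $\varepsilon\to0$. With $S=\Sigma^{1/2}$ and $c(n)=E[\xi\,U^n\xi]$ this yields
\begin{equation}\label{eq:3.2}
 T_1^2\le\frac1N\sum_{n,n'\in\Lambda}S_{nn'}^2\,c(n-n'),\qquad T_2^2\le\|\zeta\|^2\,\frac{\tr S}N.
\end{equation}
By Lemma \ref{lem:3.1}, $T_2\to0$. The weights $S_{nn'}^2/N$ sum to $N^{-1}\tr\Sigma=1$. Moreover $S_{nn'}^2\le S_{nn}S_{n'n'}\le S_{nn}$. So for fixed $R$ the pairs with $|n-n'|\le R$ have total weight at most $(2R+1)^dN^{-1}\tr S$, which tends to $0$. Hence $\limsup_NT_1^2\le\sup_{|n|>R}|c(n)|$ for every $R$.
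\end{proof}

\begin{propos}\label{prop:3.3}
The spaces $\cH^{\rm s}$ and $\cH^{\rm ac}$ are independent.
\end{propos}

\begin{proof}
Elements with bounded spectral density are dense in $\cH^{\rm ac}$. By \eqref{eq:2.1} it is enough to show $\kappa_{a,b}(s,r)=0$ for $a,b\ge1$, with $s,r$ as in Lemma \ref{lem:3.2}. Take $P=A_{a-1,b}$. By \eqref{eq:2.5} the left side of \eqref{eq:3.1} is $\kappa_{a,b}(s,r)^2$. If $a=1$, then $\xi=0$ and we are done.

If $a\ge2$, then $\xi=(a-1)A_{a-2,b}(s,r)$. Since $b\ge1$, each product in the expansion of \eqref{eq:2.6} contains a linking cumulant with argument $U^nr$. By the Riemann--Lebesgue lemma, $U^nr\rightharpoonup0$ as $|n|\to\infty$. By Lemma \ref{lem:2.2}\,a) that cumulant tends to $0$ along every sequence $|n_k|\to\infty$ on which $U^{n_k}s$ converges weakly. The other factors are bounded. So the right side of \eqref{eq:3.1} vanishes.
\end{proof}

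For $u\in\cH$ with $\|u\|=1$ define the set of almost return times
\begin{equation}\label{eq:3.3}
 V(u)=\{n\in\integer^d:\|U^nu-u\|\le1/2\}=\{n\in\integer^d:\hat\sigma_u(n)\ge7/8\}.
\end{equation}
It is symmetric and contains $0$. A set $V$ with these two properties is an \emph{approximate subgroup} if $V+V\subset V+F$ for some finite set $F$. The dichotomy in the next proof is of the concentration--compactness type of \citet{Lions}.

\begin{lemma}\label{lem:3.4}
Let $\cK\subset\cH^{\rm s}$ be a closed invariant subspace. Suppose that there is no unit vector $u\in\cK$ for which $V(u)$ is an infinite approximate subgroup. Then every element of $\cK$ is Gaussian.
\end{lemma}

\begin{proof}
Fix $p\ge3$, and suppose that $M=\sup\{|\kappa_p(h)|:h\in\cK,\ \|h\|=1\}$ is positive. It is finite by \eqref{eq:2.1}. Fix $0<\delta<1/4$. The function $\phi(t)=t^p+(1-t^2)^{p/2}$ is smaller than $1$ on $(0,1)$. Choose $0<\eta<1/2$ with $\phi<1-\eta$ on $[\delta,\sqrt{1-\delta^2}]$, and a unit vector $u\in\cK$ with $|\kappa_p(u)|\ge(1-\eta)M$.

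Suppose that $U^{n_k}u\rightharpoonup v$. Then $v\in\cK$ and $\|U^{n_k}u-v\|^2\to1-\|v\|^2$. By stationarity $\kappa_p(U^{n_k}u)=\kappa_p(u)$, so Lemma \ref{lem:2.2}\,b) gives $(1-\eta)M\le M\phi(\|v\|)$. Therefore
\begin{equation}\label{eq:3.4}
 \text{either}\quad\|v\|<\delta\qquad\text{or}\qquad\lim_k\|U^{n_k}u-v\|<\delta.
\end{equation}
In the second case $n_k-n_l\in V:=V(u)$ for all large $k,l$.

For $n\in V+V$ we have $\|U^nu-u\|\le1$, that is, $E[u\,U^nu]\ge1/2$. So the first case in \eqref{eq:3.4} cannot occur along a sequence in $V+V$. By weak compactness, $V+V$ contains no infinite sequence whose pairwise differences all lie outside $V$. A maximal subset $F\subset V+V$ with this property is thus finite, and $V+V\subset V+F$. By hypothesis $V$ is finite. Hence the second case in \eqref{eq:3.4} cannot occur when $|n_k|\to\infty$. So every weak limit point of $U^nu$, $|n|\to\infty$, has norm less than $\delta$. By Lemma \ref{lem:2.2}\,a) and \eqref{eq:2.1},
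\begin{equation}\label{eq:3.5}
 \limsup_{|n|\to\infty}|\kappa_{a,b}(u,U^nu)|\le C_{a+b}\,\delta\qquad(a,b\ge1).
\end{equation}

Now apply Lemma \ref{lem:3.2} with $s=u$, $r=0$ and $P=A_{p-1,0}$. By \eqref{eq:2.5} the left side of \eqref{eq:3.1} is $\kappa_p(u)^2$, and $\xi=(p-1)A_{p-2,0}(u,0)$. By the expansion of \eqref{eq:2.6} and by \eqref{eq:3.5}, the right side is at most $C'_p\delta$, where $C_p'$ depends only on $p$. Thus $M^2/4\le C'_p\delta$. Since $\delta$ is arbitrary, this is a contradiction. So $\kappa_p$ vanishes on $\cK$ for all $p\ge3$.
\end{proof}

\begin{theorem}[Spectral decomposition of log-concave processes]\label{theo:3.5}
Let $X=(X_n)_{n\in\integer}$ be a centered stationary log-concave process on $\real^m$. Then $X^{\rm pp}$, $X^{\rm sc}$ and $X^{\rm ac}$ are independent, and $X^{\rm sc}$ is Gaussian.
\end{theorem}

\begin{proof}
Let $u\in\cH^{\rm sc}$ be a unit vector, and suppose that $V=V(u)$ is infinite with $V+V\subset V+F$, $F$ finite. Choose $v\in V$ with $v>\max_{f\in F}|f|$. For every $w\in V$ some point $w+v-f$, $f\in F$, lies in $V$, and $0<v-f<2v$. So $V$ has bounded gaps. By \eqref{eq:3.3} and Wiener's lemma, $\sigma_u$ has an atom, which is impossible. Lemma \ref{lem:3.4} shows that every element of $\cH^{\rm sc}$ is Gaussian. Hence $X^{\rm sc}$ is a Gaussian process.

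Let $h\in\cH^{\rm pp}$ and $h'\perp\cH^{\rm pp}$. The sequence $U^nh$ is almost periodic, so $\{n:\|U^nh-h\|<\varepsilon\}$ has positive lower density for each $\varepsilon>0$. By Wiener's lemma $E[g\,U^nh']\to0$ in density for every $g\in\cH$. So there is a sequence with $U^{n_k}h\to h$ and $U^{n_k}h'\rightharpoonup0$. By stationarity, \eqref{eq:2.1} and Lemma \ref{lem:2.2}\,a), we get for $a,b\ge1$
\begin{equation}\label{eq:3.6}
 \kappa_{a,b}(h,h')=\kappa_{a,b}(U^{n_k}h,U^{n_k}h')=\kappa_{a,b}(h,U^{n_k}h')+o(1)\to0.
\end{equation}
Thus $\cH^{\rm pp}$ is independent of $\cH^{\rm sc}\oplus\cH^{\rm ac}$. Together with Proposition \ref{prop:3.3} this gives the independence of the three components.
\end{proof}

\begin{cor}[Spectral measures that force Gaussianity]\label{cor:3.6}
Let $\sigma$ be a finite symmetric measure on $\torus$. Every centered real stationary log-concave process with spectral measure $\sigma$ is Gaussian if and only if $\sigma$ is continuous and singular.
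\end{cor}

\begin{proof}
Sufficiency is Theorem \ref{theo:3.5}. For necessity, suppose first that $\sigma$ has a nonzero absolutely continuous part with density $f$. Let $(c_k)$ be the Fourier coefficients of $\sqrt f$, and let $(\xi_k)$ be i.i.d.\ uniform with mean $0$ and variance $1$. Then $\sum_kc_k\xi_{n-k}$ is log-concave, has spectral density $f$, and has fourth cumulant $\kappa_4(\xi_0)\sum_k c_k^4\neq0$. If $\sigma$ has an atom at $\theta$, use instead $\operatorname{Re}(\zeta e^{in\theta})$ with $\zeta$ uniform on a centered disc of suitable radius. In both cases add an independent Gaussian process carrying the rest of $\sigma$. This preserves log-concavity and all cumulants of order at least $3$.
\end{proof}

\begin{Remark}\label{rem:3.7}
If a stationary log-concave process is bounded, then it has no singular continuous spectrum, since $X_0^{\rm sc}$ is an independent Gaussian summand of $X_0$. This applies to all stationary limits of convex models with bounded spins, whatever the range of the interaction.
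\end{Remark}

\section{Stationary couplings and the isomorphism theorem}\label{sec:4}

We turn to the absolutely continuous component, again on $\integer^d$. The space $\cH^{\rm ac}$ is an orthogonal sum of at most $m$ cyclic subspaces. Each has a generator whose spectral density is an indicator function. Let $r^1,\dots,r^m$ be these generators, some possibly zero, and put $R_n=(U^nr^1,\dots,U^nr^m)$. Then $R$ is a stationary log-concave field that generates the same $\sigma$-field as $\cH^{\rm ac}$. The covariance matrix of $R_\Lambda=(R_n)_{n\in\Lambda}$ is at most $I$.

We observe $R$ through noise, as in the stochastic localization of \citet{Eldan}. This construction was used by \citet{NSZ} to represent Ising models on trees as factors of i.i.d.\ fields. Let $(B_n)$ be independent standard Brownian motions in $\real^m$, independent of $R$, and put
\begin{equation}\label{eq:4.1}
 Y_n(t)=tR_n+B_n(t),\qquad M_n(t)=E[R_n\mid Y(s),\,s\le t]=E[R_n\mid Y(t)].
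\end{equation}
The last equality holds because the bridges $Y(s)-\frac stY(t)$, $s\le t$, are independent of $(R,Y(t))$. We take a progressively measurable version of $M_0$ and define $M_n$ by shifting it.

A \emph{stationary coupling} of two fields is a coupling that is invariant under the simultaneous shift. Part b) below turns a convexity inequality on finite windows into a one-site inequality for all stationary couplings. \citet{RS} use a step of this kind to identify optimal stationary couplings.

\begin{lemma}\label{lem:4.1}
Let $t>0$.
\begin{enumerate}[a)]
\item $\|M_0(t)\|^2\le m\sqrt{2t}$.
\item Every stationary coupling of two copies $(Y,M)$ and $(Y',M')$ satisfies
\[
 \|M_0(t)-M_0'(t)\|\le t^{-1}\|Y_0(t)-Y_0'(t)\|.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\Phi(y)=\log E\exp(\langle y,R_\Lambda\rangle-t|R_\Lambda|^2/2)$. Then
\[
 M^\Lambda:=E[R_\Lambda\mid Y_\Lambda(t)]=\nabla\Phi(Y_\Lambda(t)),\qquad A_t:=\Cov(R_\Lambda\mid Y_\Lambda(t))=\nabla^2\Phi(Y_\Lambda(t)).
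\]
The conditional law is a log-concave measure times a Gaussian factor. So $0\le\nabla^2\Phi\le I/t$ by the inequality of \citet{BL}.

The error $\|M_n^\Lambda-M_n(t)\|$ decreases as $\Lambda$ grows. By martingale convergence and stationarity it is small whenever $\Lambda$ contains a large cube around $n$. Hence
\begin{equation}\label{eq:4.2}
 \frac1N\sum_{n\in\Lambda}\|M^\Lambda_n-M_n(t)\|^2\to0.
\end{equation}

a) Let $\tau$ be the matrix of Proposition \ref{prop:2.1} for $Z=R_\Lambda$. We use \eqref{eq:2.2} conditionally on the Brownian motions. Since $E\|\tau\|_{\HS}^2\le2mN$ and $E\tr A_t^2\le t^{-1}E\tr A_t\le mN/t$, we obtain
\begin{equation}\label{eq:4.3}
 E|M^\Lambda|^2=E\langle R_\Lambda,\nabla\Phi(tR_\Lambda+B_\Lambda(t))\rangle=t\,E\tr(\tau A_t)\le mN\sqrt{2t}.
\end{equation}
Divide by $N$ and use \eqref{eq:4.2}.

b) The map $\nabla\Phi$ is $t^{-1}$-Lipschitz. By joint stationarity,
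\[
 \frac1NE|M^\Lambda-M'^\Lambda|^2\le\frac1{Nt^2}E|Y_\Lambda(t)-Y'_\Lambda(t)|^2=t^{-2}\|Y_0(t)-Y'_0(t)\|^2.
\]
By \eqref{eq:4.2} the left side tends to $\|M_0(t)-M_0'(t)\|^2$.
\end{proof}

We use two results of Ornstein theory for $\integer^d$-actions (\citealp{OW}). Nontrivial factors of Bernoulli shifts are Bernoulli, and Bernoulli shifts of equal entropy are isomorphic. Infinite entropy is allowed in both.

\begin{propos}\label{prop:4.2}
If $\cH^{\rm ac}\ne\{0\}$, then it generates a Bernoulli system of infinite entropy.
\end{propos}

\begin{proof}
The innovation processes
\[
 W_n(t)=Y_n(t)-\int_0^tM_n(s)\,ds
\]
are continuous martingales in the filtration of $Y$, with the same covariations as the $B_n$. By L\'evy's theorem they are i.i.d.\ Brownian motions. As in the Yamada--Watanabe argument, take two copies $(Y,M)$ and $(Y',M')$ that share $W$ and are conditionally independent given $W$. This coupling is stationary. Put
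\[
 D(t)=\int_0^t\|M_0(s)-M'_0(s)\|\,ds,\qquad\text{so that}\quad\|Y_0(t)-Y'_0(t)\|\le D(t).
\]
By Lemma \ref{lem:4.1}\,b), $D'(t)\le D(t)/t$ almost everywhere, so $D(t)/t$ is nonincreasing. By Lemma \ref{lem:4.1}\,a), $D(t)\le Ct^{5/4}$. Hence $D=0$ and $Y=Y'$ almost surely. Conditional independence now implies that $Y$ is a function of $W$. So is $R_n=\lim_{t\to\infty}Y_n(t)/t$. Thus $R$ is a factor of an i.i.d.\ field, and therefore Bernoulli.

It remains to compute the entropy. Let $v=\|R_0\|^2>0$ and $e(t)=E\tr A_t$. The standard identities for the Gaussian channel (see \citealp{GSV,Eldan}) are
\[
 I(R_\Lambda;Y_\Lambda(t))=\frac12\int_0^te(s)\,ds,\qquad e'(t)=-E\tr A_t^2,
\]
where $I(\cdot\,;\cdot)$ is mutual information. Since $A_t\le I/t$, the function $te(t)$ is nondecreasing. By \eqref{eq:4.3} there is $t_0>0$, independent of $\Lambda$, with $e(t_0)\ge Nv/2$. Therefore
\[
 I(R_\Lambda;Y_\Lambda(t))\ge\tfrac14Nvt_0\log(t/t_0)\qquad(t\ge t_0).
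\]
Let $Q_n$ be $R_n$ rounded down to the lattice $t^{-1/2}\integer^m$. It has finite Shannon entropy $H(Q_n)$. Moreover
\[
 I(R_\Lambda;Y_\Lambda(t))\le H(Q_\Lambda)+I(R_\Lambda;Y_\Lambda(t)\mid Q_\Lambda)\le H(Q_\Lambda)+\frac t2E|R_\Lambda-Q_\Lambda|^2\le H(Q_\Lambda)+\frac{mN}2.
\]
So the factor $Q$ has entropy at least $\frac14vt_0\log(t/t_0)-m/2$. Let $t\to\infty$.
\end{proof}

\begin{theorem}[Isomorphism theorem for log-concave processes]\label{theo:4.3}
Let $X=(X_n)_{n\in\integer}$ be a centered stationary log-concave process on $\real^m$. Then $X^{\rm ac}$ is zero or Bernoulli of infinite entropy. The process $X$ is ergodic if and only if $\sigma$ has no atoms. In that case it is isomorphic, as a measure preserving system, to the centered Gaussian process with the same covariance.
\end{theorem}

\begin{proof}
The first assertion is Proposition \ref{prop:4.2}. If $\sigma$ has an atom at $\theta$, there is a nonzero $\zeta\in\cH+i\cH$ with $U^n\zeta=e^{in\theta}\zeta$. The law of $\zeta$ is centered and log-concave, so its support contains a segment. Thus the invariant function $|\zeta|$ is not constant, and $X$ is not ergodic.

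Suppose that $\sigma$ has no atoms, and let $G$ be the Gaussian process with the same covariance. By Theorem \ref{theo:3.5}, $X$ is isomorphic to the product of $X^{\rm sc}$ and $X^{\rm ac}$, and $X^{\rm sc}$ has the same law as $G^{\rm sc}$. Since $G$ is log-concave too, $X^{\rm ac}$ and $G^{\rm ac}$ are both zero or both Bernoulli of infinite entropy. So $X$ is isomorphic to $G$, which is ergodic.
\end{proof}

\begin{Remark}\label{rem:4.4}
The Gaussian theory (see \citealp{CFS}) now carries over to a log-concave process $X$ that is not identically zero.
\begin{enumerate}[a)]
\item $X$ is ergodic if and only if it is weakly mixing. It is mixing if and only if its covariances tend to zero, and it is then mixing of all orders.
\item $X$ is a $K$-process if and only if it is Bernoulli, and this holds exactly when $\sigma$ is absolutely continuous.
\item Two ergodic log-concave processes with the same covariance are isomorphic.
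\end{enumerate}
\end{Remark}

\section{Log-concave random fields}\label{sec:5}

Pinsker's product structure holds in every dimension, with no condition on the spectrum.

\begin{theorem}[Pinsker's conjecture for log-concave fields]\label{theo:5.1}
Let $X$ be a centered stationary log-concave field on $\integer^d$. Its dynamical system is the product of the factors generated by $\cH^{\rm s}$ and by $\cH^{\rm ac}$. The first has entropy zero. The second is trivial or Bernoulli of infinite entropy.
\end{theorem}

\begin{proof}
In view of Propositions \ref{prop:3.3} and \ref{prop:4.2}, only the statement on zero entropy remains. It is classical, and we recall a short argument. Let $s\in\cH^{\rm s}$, let $Q_n$ be a finite valued Borel function of $U^ns$, the same for all $n$, and let $(g_n)$ be i.i.d.\ standard normal and independent of $X$. With $\Sigma$ as in Lemma \ref{lem:3.1},
\begin{align*}
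 H(Q_\Lambda)&\le I\big((U^ns)_{n\in\Lambda};(U^ns+\varepsilon g_n)_{n\in\Lambda}\big)+N\,H(Q_0\mid s+\varepsilon g_0)\\
 &\le\tfrac12\log\det(I+\varepsilon^{-2}\Sigma)+N\,H(Q_0\mid s+\varepsilon g_0).
\end{align*}
The first term is at most $\varepsilon^{-1}\tr\Sigma^{1/2}=o(N)$. Also $H(Q_0\mid s+\varepsilon g_0)\to0$ as $\varepsilon\to0$. So $Q$ has entropy zero. Countably many such fields $Q$ generate the factor.
\end{proof}

Gaussianity of the singular continuous component, on the other hand, fails for $d\ge2$.

\begin{Example}\label{ex:5.2}
Let $X_{(j,k)}=\xi_j$, where the $\xi_j$ are i.i.d.\ uniform on $[-1,1]$. This field is ergodic, log-concave and bounded. Its spectral measure is uniform on the circle $\{\theta_2=0\}$, so it is continuous and singular.
\end{Example}

We show that such flat pieces of the spectrum are the only obstruction. Regard $\sigma$ as a periodic measure on $\real^d$. For a unit vector $\omega$, let $A_\omega$ be the union of those affine hyperplanes orthogonal to $\omega$ that have positive $\sigma$-measure. There are only countably many of them, so $A_\omega$ is a symmetric periodic set of Lebesgue measure zero. Let $\cH^{\rm fl}$ be the closed span of all the spaces $\cH(A_\omega)$, and write
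\begin{equation}\label{eq:5.1}
 \cH=\cH^{\rm fl}\oplus\cH^{\rm cu}\oplus\cH^{\rm ac},\qquad\cH^{\rm cu}=\cH^{\rm s}\ominus\cH^{\rm fl}.
\end{equation}
We call the first two summands \emph{flat} and \emph{curved}. The spectral measure of an element of $\cH^{\rm cu}$ vanishes on every affine hyperplane. For $d=1$, \eqref{eq:5.1} is the decomposition \eqref{eq:1.2}.

\begin{lemma}\label{lem:5.3}
Let $\rho$ be a complex measure on $\torus^d$ such that $|\rho|$ vanishes on all affine hyperplanes orthogonal to $\omega$. Then for every $R>0$,
\[
 \frac1T\int_0^T\max\{|\hat\rho(n)|:n\in\integer^d,\ |n-t\omega|\le R\}\,dt\to0\qquad(T\to\infty),
\]
where an empty maximum is $0$.
\end{lemma}

\begin{proof}
Regard $\rho$ as a measure on $[-\pi,\pi)^d$. Then $\hat\rho$ extends to a Lipschitz function on $\real^d$. For fixed $y$, the function $t\mapsto\hat\rho(t\omega+y)$ is the Fourier transform of a continuous measure on $\real$. By Wiener's lemma the averages of its modulus tend to $0$. Now let $y$ run through a fine finite net of the ball of radius $R$.
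\end{proof}

\begin{theorem}[Spectral decomposition of log-concave fields]\label{theo:5.4}
Let $X$ be a centered stationary log-concave field on $\integer^d$ with values in $\real^m$. The three spaces in \eqref{eq:5.1} are independent, and $\cH^{\rm cu}$ is a Gaussian space. If $\sigma$ vanishes on all affine hyperplanes, then $X$ is isomorphic to the centered Gaussian field with the same covariance.
\end{theorem}

\begin{proof}
Let $u\in\cH^{\rm cu}$ be a unit vector, and suppose that $V(u)$ is an infinite approximate subgroup. By Lemma \ref{lem:B} there are $\omega$ and $R$ such that every point $t\omega$ lies within distance $R$ of $V(u)$. In view of \eqref{eq:3.3}, this contradicts Lemma \ref{lem:5.3} for $\rho=\sigma_u$. So $\cH^{\rm cu}$ is Gaussian by Lemma \ref{lem:3.4}.

Next fix $\omega$, and let $h\in\cH(A_\omega)$ and $h'\perp\cH(A_\omega)$. On $[-\pi,\pi)^d$ the measure $\sigma_h$ is carried by hyperplanes $\{\theta\cdot\omega=c_j\}$, $j\ge1$. For $\theta$ in the $j$-th hyperplane,
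\[
 |e^{in\cdot\theta}-1|\le|e^{itc_j}-1|+\pi\sqrt d\,|n-t\omega|.
\]
The map $t\mapsto(t\omega\bmod\integer^d,e^{itc_1},\dots,e^{itc_J})$ is a homomorphism into a compact group. So it visits each neighbourhood of the identity on a set of times of positive density. Hence, for each $\varepsilon>0$, there is a set of $t$ of positive density for which some $n$ satisfies $|n-t\omega|\le1$ and $\|U^nh-h\|<\varepsilon$.

For each $g\in\cH$, the sequence $E[g\,U^nh']$ is the Fourier transform of a measure $\rho\ll\sigma_{h'}$, and Lemma \ref{lem:5.3} applies to $\rho$. A diagonal argument gives a sequence with $U^{n_k}h\to h$ and $U^{n_k}h'\rightharpoonup0$. By \eqref{eq:3.6}, $\cH(A_\omega)$ is independent of its orthogonal complement.

Consider now a cumulant with one argument in $\cH(A_\omega)$ and another in $(\cH^{\rm fl})^\perp\subset\cH(A_\omega)^\perp$. Splitting the remaining arguments along $\cH(A_\omega)\oplus\cH(A_\omega)^\perp$ shows that it vanishes. By linearity and \eqref{eq:2.1}, the same holds when the first argument is any element of $\cH^{\rm fl}$. So $\cH^{\rm fl}$ is independent of its orthogonal complement. Proposition \ref{prop:3.3} completes the proof of independence.

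If $\sigma$ vanishes on all affine hyperplanes, then $\cH^{\rm fl}=\{0\}$, and the isomorphism follows as in Theorem \ref{theo:4.3}.
\end{proof}

For $d\ge2$ we do not classify the zero entropy systems generated by the flat part.

\begin{Example}\label{ex:5.5}
Let $X$ be a real ergodic log-concave field on $\integer^2$ that solves the discrete Helmholtz equation
\[
 \sum_{|e|=1}X_{n+e}=aX_n,\qquad a\ne0.
\]
After centering, its spectral measure is carried by the null set $\{2\cos\theta_1+2\cos\theta_2=a\}$. This set contains no line. By analyticity it meets every line in a countable set. As in the proof of Theorem \ref{theo:4.3}, ergodicity excludes atoms. So $\cH=\cH^{\rm cu}$, and $X$ is a Gaussian random wave.
\end{Example}

\appendix
\section*{Appendix}

\section{Proof of Proposition \ref{prop:2.1}}\label{sec:A}

Assume first that $Z$ has density $e^{-V}$ on a bounded open convex set $O$, where $V$ is convex and smooth with all derivatives bounded on $O$. We use the following facts on moment measures (see \citealp{CEK}, and \citealp{Kl14} for the regularity and the Hessian bound). There is a smooth convex function $\psi$ on $\real^k$ such that $d\nu=e^{-\psi}dx$ is a probability measure and $\nabla\psi$ is a diffeomorphism onto $O$ that maps $\nu$ to the law of $Z$. The Hessian $H=\nabla^2\psi$ is positive definite and bounded.

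Put $\tau=H\circ(\nabla\psi)^{-1}$. Integration by parts gives
\[
 \int\nabla\psi\,f(\nabla\psi)\,d\nu=\int H\nabla f(\nabla\psi)\,d\nu.
\]
This is \eqref{eq:2.2}, and for linear $f$ it gives $E\tau=\Sigma$. Lower indices will denote derivatives, $(H^{ab})=H^{-1}$, and repeated indices are summed. The inequality of \citet{BL} states that
\begin{equation}\label{eq:A.1}
 \Var_\nu g\le\int H^{ab}g_ag_b\,d\nu.
\end{equation}
For $g=f(\nabla\psi)$ this is \eqref{eq:2.3}.

To prove \eqref{eq:2.4}, we differentiate the change of variables formula $\log\det H=V(\nabla\psi)-\psi$. One differentiation shows that
\[
 Lg:=H^{ab}g_{ab}-V_a(\nabla\psi)g_a=e^\psi\partial_a\big(e^{-\psi}H^{ab}g_b\big),
\]
so $L$ is symmetric with respect to $\nu$. A second differentiation gives
\begin{equation}\label{eq:A.2}
 LH=-H+H\,\nabla^2V(\nabla\psi)\,H+Q,\qquad Q_{ij}=\tr(H^{-1}H_iH^{-1}H_j),
\end{equation}
where $H_i=\partial_iH$. Put $S=\tr(BHBH)$ and $D=H^{ab}\tr(BH_aBH_b)$. Since $\nabla^2V\ge0$, \eqref{eq:A.2} implies
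\[
 \tfrac12LS\ge-S+\tr(BHBQ)+D.
\]
At a given point, choose linear coordinates in which $H=I$ and $B=\operatorname{diag}(b_i)$. Since $\psi_{ijl}$ is symmetric in its indices,
\[
 \tr(BHBQ)=\sum_{i,j,l}b_i^2\psi_{ijl}^2\ge\sum_{i,j,l}b_ib_j\psi_{ijl}^2=D\ge0.
\]
Therefore
\begin{equation}\label{eq:A.3}
 \tfrac12LS\ge2D-S.
\end{equation}

We want to integrate \eqref{eq:A.3}. The function $L\psi=k-\langle\nabla V(\nabla\psi),\nabla\psi\rangle$ is bounded, and the sublevel sets of $\psi$ are compact. With $\Gamma=H^{ab}\psi_a\psi_b$, integration by parts gives
\[
 \int_{\{\psi<t\}}\Gamma\,d\nu=\int(t-\psi)_+\,L\psi\,d\nu=O(t)\qquad(t\to\infty).
\]
Let $\chi_j=\eta(\psi/j)$, where $\eta$ is smooth and nonincreasing, $\eta=1$ on $(-\infty,1]$ and $\eta=0$ on $[2,\infty)$. Then $L\chi_j=j^{-1}\eta'(\psi/j)L\psi+j^{-2}\eta''(\psi/j)\Gamma$, so $\int|L\chi_j|\,d\nu=O(1/j)$. Since $S$ is bounded, $\int\chi_jLS\,d\nu=\int SL\chi_j\,d\nu\to0$. By \eqref{eq:A.3} and Fatou's lemma, $2\int D\,d\nu\le\int S\,d\nu$.

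Now apply \eqref{eq:A.1} to the entries of $B^{1/2}HB^{1/2}$ and sum. This gives
\[
 E\|B^{1/2}(\tau-\Sigma)B^{1/2}\|_{\HS}^2=\int S\,d\nu-\tr(B\Sigma B\Sigma)\le\int D\,d\nu\le\frac12\int S\,d\nu.
\]
So $\int S\,d\nu\le2\tr(B\Sigma B\Sigma)$, and \eqref{eq:2.4} follows.

For general $Z$, add a small independent Gaussian vector, condition on a large ball, and recenter. This gives vectors $Z_j$ of the kind just treated that converge to $Z$ in law and with all moments. Their matrices $\tau_j$ are bounded in $L^2$. So, along a subsequence, $(Z_j,\tau_j)$ converges in law to some pair $(Z,\tilde\tau)$. The relations $E\tau=\Sigma$, \eqref{eq:2.2} and \eqref{eq:2.3} pass to the limit by uniform integrability, and \eqref{eq:2.4} does so by Fatou's lemma. Finally put $\tau=E[\tilde\tau\mid Z]$, which preserves \eqref{eq:2.4} by Jensen's inequality. \qed

\section{Approximate subgroups of \boldmath$\integer^d$}\label{sec:B}

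The following lemma is part of a theorem of Schreiber; see \citet{Fish}. We include a proof.

\begin{lemma}\label{lem:B}
If $V\subset\integer^d$ is an infinite approximate subgroup, then the distance to $V$ is bounded on some line through the origin.
\end{lemma}

\begin{proof}
Let $\rho(x)$ be the distance from $x\in\real^d$ to $V$. The function $\rho$ is even and $1$-Lipschitz. Let $V+V\subset V+F$, with $F$ contained in the ball of radius $R$. Then
\[
 \rho(x+y)\le\rho(x)+\rho(y)+R.
\]
By Fekete's lemma the limit
\[
 q(x)=\lim_{t\to\infty}\frac{\rho(tx)}t=\inf_{t>0}\frac{\rho(tx)+R}t
\]
exists. It is a seminorm with $q\le\rho+R$. By the Lipschitz property the convergence is uniform on the unit sphere. So there is $R_1$ with $\rho(y)\le q(y)+|y|/2$ for $|y|\ge R_1$.

Since $q\le R$ on the unbounded set $V$, the kernel of $q$ contains a line. Let $x$ lie on this line, let $v$ be a nearest point of $V$, and put $y=x-v$. Then $q(y)\le R$. If $|y|\ge R_1$, we obtain
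\[
 |y|=\rho(x)\le\rho(y)+R\le2R+|y|/2.
\]
Thus $\rho(x)\le\max(R_1,4R)$.
\end{proof}

\end{document}
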